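\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ct}{\widetilde{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\hm}{\hat m}
\newcommand{\hs}{\hat s}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Step}[1]{\smallskip\noindent\textbf{Step #1.} }

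\title[Weyl law for Kerr]{A Weyl law for the quasinormal modes of Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves a Weyl law for the quasinormal frequencies of every rotating subextremal Kerr black hole. The number of frequencies of modulus at most $R$ is asymptotic to $cR^3$, with the same constant $c>0$ for scalar, electromagnetic and gravitational perturbations. All overtones are counted, up to the branch cut on the negative imaginary axis.

We also show that the rescaled frequencies equidistribute on every sheet of the logarithmic cover. The limit is described by a mixed complex Monge--Amp\`ere measure built from the radial and angular action integrals, and it puts no mass on the cut.
\end{abstract}

\maketitle

\section{Introduction}

A perturbed black hole rings down at a discrete set of complex frequencies, called quasinormal frequencies -- see \cite{BCS} for a survey and \cite[Chapter 5]{DZ} for mathematical background. They take the place of the eigenvalues $\omega_j^2$ of the Laplacian on a compact manifold, and one would like to know which global properties of eigenvalues they share. Oltman--Pineau \cite{OP} recently obtained a Poisson formula for Schwarzschild--de Sitter frequencies. Here we consider the other basic property, Weyl's law. For a compact three-manifold $Y$ it reads
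\begin{equation}\label{eq:weyl}
\#\{j:0\le\omega_j\le R\}=\frac{\operatorname{Vol}(Y)}{6\pi^2}R^3+o(R^3).
\end{equation}
For scattering resonances such asymptotics are rare. They are known for radial potentials \cite{Zw,Ste} and for generic members of certain families \cite{Ch,DV}. Jaramillo, Macedo, Meneses-Rojas, Raffaelli and Al Sheikh \cite{JM} proposed that an analogue of \eqref{eq:weyl} holds for black holes. Their computations for Schwarzschild also suggest that the constant does not depend on the spin of the field.

Rigorous results began with strips $\im\omega>-C$. These were treated by S\'a Barreto--Zworski \cite{SZ} for spherical black holes and by Dyatlov \cite{Dy12,Dy15} for rotating ones with positive cosmological constant. Beyond strips, J\'ez\'equel \cite{Je} proved the upper bound $O(R^3)$ for Schwarzschild--de Sitter. Hitrik--Zworski \cite{HZ} described the frequencies of spherical black holes in a narrow sector below the real axis and obtained a matching lower bound. The closest result to ours is that of Stucker \cite{St26}, who proved a Weyl law for scalar waves on Schwarzschild in such a sector. For a rotating Kerr black hole we know of no polynomial bound in the literature on the number of frequencies in large discs.

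We prove the Weyl law for Kerr in the whole cut plane, for all spins and for all nonzero subextremal angular momenta.

\subsection{Weyl law for the Teukolsky equation}

Fix $0<a<M$ and a spin $s\in\frac12\Z$. The values $|s|=0,1,2$ describe scalar, electromagnetic and gravitational perturbations. Put
\begin{gather*}
\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-),\qquad r_-<r_+,\\
K=(r^2+a^2)\omega-am,\qquad L=a\omega(1-x^2)-m .
\end{gather*}
The Teukolsky equation \cite{Te} has separated solutions $e^{-i\omega t+im\phi}\Delta^{-s/2}\psi(r)S(\cos\vartheta)$, $m\in s+\Z$, where
\begin{align}
(\Delta\p_r)^2\psi&=\big(\lambda\Delta-(K-is(r-M))^2-4is\omega r\Delta\big)\psi,\label{eq:R}\\
((1-x^2)\p_x)^2S&=\big((L-sx)^2+(4as\omega x-\lambda)(1-x^2)\big)S.\label{eq:A}
\end{align}
(Our $\lambda$ is Teukolsky's separation constant plus $s$.) A mode must be regular on the axis, regular at the future event horizon, and outgoing at infinity. The corresponding normalized solutions are
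\begin{align*}
S_\pm&=(1\mp x)^{|m\pm s|/2}(1+O(1\mp x)),\\
\psi_+&=(r-r_+)^\nu(1+O(r-r_+)),\qquad \nu=-\frac{iK(r_+)}{r_+-r_-}-\frac s2,\\
\psi_\infty&\sim e^{i\omega r}r^{2iM\omega-1-s},\qquad |r|\to\infty,\quad \arg r=\tfrac\pi2-\arg\omega .
\end{align*}
The solution $\psi_\infty$ is continued to $(r_+,\infty)$ through large $|r|$. It is holomorphic for $\omega$ in the logarithmic cover $\Ct$ of $\C\setminus\{0\}$. The \emph{physical sheet} is
\[
\Sigma=\{\omega\in\Ct:-\pi/2<\arg\omega<3\pi/2\}.
\]
Let $W(\psi,\tilde\psi)=D(\psi'\tilde\psi-\psi\tilde\psi')$, with $D=\Delta$ or $D=1-x^2$, and define
\begin{equation}\label{eq:FG}
F_m(\omega,\lambda)=\frac{W(\psi_+,\psi_\infty)}{\Gamma(1+2\nu)},\qquad G_m(\omega,\lambda)=W(S_-,S_+).
\end{equation}
The Gamma function cancels the poles of $\psi_+$. Thus $F_m$ is holomorphic on $\Ct\times\C$, and $G_m$ is entire. Moreover, $F_m=0$ exactly when $(r-r_+)^{-\nu}\psi_\infty$ is holomorphic at $r_+$. This includes the case in which $\psi_+/\Gamma(1+2\nu)$ vanishes identically, called the resonant condition in \cite{OP}, since then every solution is regular at the horizon.

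\begin{defi}[Quasinormal frequencies]\label{def:qnf}
We call $\omega\in\Ct$ a quasinormal frequency with azimuthal number $m$ if $F_m(\omega,\lambda)=G_m(\omega,\lambda)=0$ for some $\lambda$. Each triple $(m,\omega,\lambda)$ is counted with the intersection multiplicity of the curves $\{F_m=0\}$ and $\{G_m=0\}$. The resulting counting measure on $\Ct$ is denoted by $n_m$, and $n=\sum_m n_m$.
\end{defi}

This is the classical definition \cite{Te,Le}. Where an angular eigenvalue $\lambda_\ell(\omega)$ is simple, the multiplicity is the order of the zero of $F_m(\omega,\lambda_\ell(\omega))$. For operator-theoretic definitions when $s=0$, see \cite{St24,GW}.

\begin{theorem*}[Main result]
Let $0<a<M$ and $s\in\frac12\Z$. Let $N(R)$ be the number of quasinormal frequencies $\omega\in\Sigma$ with $1\le|\omega|\le R$. Then
\[
N(R)=c(M,a)R^3+o(R^3),\qquad R\to\infty,
\]
where $0<c(M,a)<\infty$ is independent of $s$ and is given by \eqref{eq:const}.
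\end{theorem*}

The lower cutoff keeps us away from the branch point. Replacing $1$ by another positive number changes $N(R)$ by a constant.

\begin{rem}
There are no frequencies with $0<\arg\omega<\pi$ by mode stability \cite{Wh}. The main result therefore shows that $\sum e^{-i\omega t}$, summed over the frequencies in $\Sigma$ with $|\omega|\ge1$, converges to a distribution on $t>0$. This is the Kerr analogue of the spectral side of the global trace formula in \cite{OP}.
\end{rem}

\subsection{The limiting distribution}

The main result follows from an equidistribution theorem on all sheets.

\begin{theorem}[Equidistribution]\label{thm:equi}
There is a positive Radon measure $\mu$ on $\Ct$, independent of $s$ and homogeneous of degree $3$, such that
\[
R^{-3}\int\chi(\omega/R)\,dn(\omega)\longrightarrow\int\chi\,d\mu,\qquad \chi\in C_c(\Ct).
\]
It gives positive mass to every open sector containing the ray $\arg\omega=0$. It gives no mass to the rays $\arg\omega\in\frac\pi2+\pi\Z$.
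\end{theorem}

In particular, the proportion of frequencies within an angle $\e$ of the cut tends to zero with $\e$. Our proof of this uses $a\ne0$.

To describe $\mu$ we fix the azimuthal number and let it grow. In \eqref{eq:uv} we define two plurisubharmonic functions $u,v$ on $\Ct\times\C$. Up to an elementary term, they are the real parts of complex action integrals for the radial and angular motion of null geodesics. Write $\pr(\omega,\lambda)=\omega$.

\begin{theorem}[Large azimuthal number]\label{thm:m}
The measure $\M=dd^c(u\,dd^cv)$ is well defined, and $\pr$ is proper on its support. With $\rho=\pr_*\M$,
\[
m^{-2}\int\chi(\omega/m)\,dn_m(\omega)\longrightarrow\int\chi\,d\rho,\qquad m\to+\infty,\quad\chi\in C_c(\Ct).
\]
\end{theorem}

The Weyl constant is
\begin{equation}\label{eq:const}
c(M,a)=\frac23\int_\Sigma|\omega|^{-3}\,d\rho(\omega).
\end{equation}
We do not evaluate this integral in closed form or estimate the remainder. The cases $a=0$ and $a=M$ are not treated.

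\subsection{Outline of proof}

For $a\neq0$ the angular eigenvalues depend on $\omega$, and the angular problem is not self-adjoint. We therefore count common zeros of two functions of two variables.

\begin{enumerate}
\item After rescaling, both Wronskians have WKB asymptotics whenever there is a \emph{progressive path} (\S\ref{s:prog}). We construct these paths from geodesics of a flat metric (Appendix \ref{a:geo}). They exist outside walls on which a period of an elliptic curve is purely imaginary. This gives the limits $u,v$.
\item A monotonicity argument excludes modes whose angular momentum is much larger than their frequency, uniformly down to the branch point (\S\ref{s:free}).
\item Convergence of $\log|F_m|$ and $\log|G_m|$ does not by itself control their common zeros. The failure is measured by a positive current $Z$. The radial and angular periods are functionally independent (Appendix \ref{a:per}), which confines $Z$ to complex curves.
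\item The projection of $Z$ is then a nonnegative superharmonic function. It vanishes high in the upper half-plane, and hence everywhere (\S\ref{s:defect}).
\item Trapping makes $\rho$ nonzero, and a monodromy argument shows that $\rho$ does not charge the cut (\S\ref{s:rho}). Summing over $m$ finishes the proof.
\end{enumerate}

Several ingredients are borrowed. Progressive paths are classical \cite[Chapter 6]{Ol}. The relation between WKB exponents and the geometry of a quadratic differential appears in \cite{GMN,KNPS}, and for Heun spectra in \cite{STT}. Monodromy and complex WKB methods were applied to high overtones in \cite{MN,KH}. Plurisubharmonic functions were used to count resonances in \cite{Ch,DV}. Our mass bound is a form of Oka's inequality \cite{FS}, and Lemma \ref{l:support} is a variant of the support theorem in \cite{Ba}.

\smallskip\noindent\textbf{Notation.}
We write psh for plurisubharmonic, and $dd^c=\frac i\pi\p\bar\p$. Thus $dd^c\log|f|$ is the current of integration $[f=0]$. The positive constants $c,C$ may change from line to line. We use two standard facts.
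\begin{enumerate}
\item[(F1)] Consider a family of psh functions on a connected manifold which is locally uniformly bounded above. If their suprema over one fixed compact set are bounded below, then the family is relatively compact in $L^1_{\rm loc}$, with psh limits \cite[\S3.2]{Ho}.
\item[(F2)] If $u,v$ are locally bounded and psh, then $dd^cu\wedge dd^cv$ gives no mass to pluripolar sets, in particular to complex curves \cite{BT}.
\end{enumerate}

\section{Analysis of outgoing solutions}

The right-hand sides of \eqref{eq:R} and \eqref{eq:A} are homogeneous of degree two in $(\omega,m,s,\lambda^{1/2})$. For small $h>0$ we evaluate them at $(\omega/h,\lambda/h^2)$ and put $\hm=hm$, $\hs=hs$. Both equations become
\begin{equation}\label{eq:ode}
h^2(D\p_z)^2\psi=P\psi
\end{equation}
on an interval $J$, equal to $(r_+,\infty)$ or $(-1,1)$. The quartic polynomial $P$ is obtained by replacing $(m,s)$ with $(\hm,\hs)$. The same replacement is understood in $K$, $L$ and $\nu$. Note that $\hs\to0$ with $h$, and that at $\hs=0$
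\[
P^{\rm rad}=\lambda\Delta-K^2,\qquad P^{\rm ang}=L^2-\lambda(1-x^2).
\]
We study the psh functions
\[
u_h=h\log\big|h^{-2\nu/h}F_m(\omega/h,\lambda/h^2)\big|,\qquad v_h=h\log|G_m(\omega/h,\lambda/h^2)|.
\]
From now on $(\omega,\lambda)$ are the rescaled variables unless we say otherwise.

\subsection{Progressive paths}\label{s:prog}

Let $X=\C\setminus\{D=0\}$ and $\theta=\sqrt P\,dz/D$. Let $e_1,e_2$ be the left and right endpoints of $J$. Near each endpoint $e$ let $\Phi_e$ be the multivalued primitive of a branch of $\theta$ determined by
\begin{gather*}
\Phi_{r_+}=\nu\log(r-r_+)+o(1),\qquad \Phi_\infty=i\omega r+(2iM\omega-\hs)\log r+o(1),\\
\Phi_{\pm1}=\tfrac12|\hm\pm\hs|\log(1\mp x)+o(1).
\end{gather*}
We use these only when their leading coefficients are nonzero.

\begin{defi}[Progressive path]\label{def:prog}
A piecewise $C^1$ path $\gamma:\R\to X\setminus\{P=0\}$ from $e_1$ to $e_2$ is \emph{progressive} if the following hold.
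\begin{enumerate}
\item It is homotopic to $J$ in $X$, with its ends allowed to wind around $e_1,e_2$. The homotopy fixes the branches of $\Phi_{e_1}$, $\Phi_{e_2}$ and $\arg r$ along the ends.
\item A continuous branch of $\theta$ satisfies $c\le\re\theta(\dot\gamma)$ and $|\theta(\dot\gamma)|\le C$. It equals $d\Phi_{e_1}$ for $t\ll0$ and $-d\Phi_{e_2}$ for $t\gg0$.
\item At a finite end $e$ we have $|\gamma(t)-e|\le Ce^{-c|t|}$. At an infinite end $|\gamma(t)|\ge c|t|$, and $\arg(\omega\gamma(t))$ stays in a compact subset of $(0,\pi)$.
\end{enumerate}
Its \emph{action} is
\[
\A=\Phi_{e_1}(\gamma(t_1))+\int_{\gamma|_{[t_1,t_2]}}\theta+\Phi_{e_2}(\gamma(t_2)),\qquad t_1\ll0\ll t_2 .
\]
\end{defi}

A radial progressive path can only exist when $\nu\notin(-\infty,0]$. If $\re\nu\le0$, it spirals into $r_+$.

\begin{lemma}\label{l:wkb}
Suppose that $\gamma$ is progressive for one value of $(\omega,\lambda,\hm,\hs)$. Then it is progressive for all nearby values. For these values and small $h$, the corresponding function in \eqref{eq:FG} does not vanish, and uniformly
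\begin{equation}\label{eq:wkb}
u_h=\re(\A+2\nu-2\nu\log2\nu)+o(1),\quad\text{respectively}\quad v_h=\re\A+o(1).
\end{equation}
\end{lemma}

\begin{proof}
A small change of the parameters changes $\theta$ by a uniformly small relative error along $\gamma$. This proves the first statement. Write
\[
\psi=P^{-1/4}(y_1+y_2),\qquad hD\psi'=P^{1/4}(y_1-y_2).
\]
Then \eqref{eq:ode} becomes
\begin{equation}\label{eq:sys}
dy_1=h^{-1}\theta y_1+\kappa y_2,\qquad dy_2=-h^{-1}\theta y_2+\kappa y_1,\qquad\kappa=\tfrac14d\log P .
\end{equation}
We have $|\kappa(\dot\gamma)|\le C(1+|t|)^{-1}$. Let $\zeta$ be the continuation of $\Phi_{e_1}$ along $\gamma$. We seek $y=e^{\zeta/h}Y$ with
\[
Y_1(t)=1+\int_{-\infty}^tY_2\,\kappa,\qquad Y_2(t)=\int_{-\infty}^te^{-2(\zeta(t)-\zeta(t'))/h}Y_1(t')\,\kappa .
\]
The second equation gives $|Y_2|\le Ch(1+|t|)^{-1}\sup|Y_1|$. Hence the system is solved by iteration, and $Y=(1,0)+O(h)$.

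This solution decays at $e_1$, while any independent solution grows. It is therefore the normalized solution at $e_1$ times $P(e_1)^{-1/4}$. The same construction from $e_2$ gives $\tilde y=e^{(\A-\zeta)/h}((0,1)+O(h))$. There the normalizing factor is $P(e_2)^{-1/4}$, or $(-\omega^2)^{-1/4}$ if $e_2=\infty$. The Wronskian of the two solutions is
\[
2h^{-1}(y_1\tilde y_2-y_2\tilde y_1)=2h^{-1}e^{\A/h}(1+O(h)).
\]
Stirling's formula, applied to $\Gamma(1+2\nu/h)$, now gives \eqref{eq:wkb}.
\end{proof}

The metric $|\theta|$ is flat, with local coordinate $\zeta=\int\theta$. We call a curve \emph{straight} if it is straight in this coordinate, and \emph{vertical} if $\re\zeta$ is constant on it. At a simple zero of $P$ the total angle is $3\pi$, and three vertical rays divide it into sectors of angle $\pi$.

\begin{lemma}\label{l:round}
Let $\gamma$ satisfy (1) and (3) of Definition \ref{def:prog}, except that it may pass through simple zeros of $P$. Suppose that it consists of finitely many straight, nonvertical pieces which meet at those zeros, with angle at least $\pi$ on both sides. Suppose also that $\re\Phi_{e_j}\to-\infty$ along its ends. Then there is a progressive path with
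\begin{equation}\label{eq:var}
\re\A=\re\Phi_{e_1}(\gamma(t_1))+\int_{\gamma|_{[t_1,t_2]}}|\re\theta|+\re\Phi_{e_2}(\gamma(t_2)).
\end{equation}
\end{lemma}

\begin{proof}
At each zero, the two pieces lie in different open sectors. These sectors share a vertical ray. On their union $\zeta$ is a chart onto a slit disc, in which they become the left and right halves. Replace the corner by an arc that crosses the common ray with $\re\zeta$ strictly monotone. This does not change the total variation of $\re\zeta$.
\end{proof}

Fix $b_0$ with $a^2<b_0<r_+^2+a^2$. Since $\Delta<r^2+a^2$ for $r\ge r_+$,
\begin{equation}\label{eq:b0}
(r^2+a^2)^2-b_0\Delta\ge c(r^2+a^2)^2,\qquad r\ge r_+ .
\end{equation}

\begin{ex}[The upper half-plane]\label{ex:up}
Let $\hs=0$ and $\omega\in\Sigma$. Suppose that $\im\omega\ge C(|\re\omega|+|\hm|)$ with $C$ large, and that $\re\lambda\ge-b_0(\im\omega)^2$. By \eqref{eq:b0}, $\re P^{\rm rad}\ge c|\omega|^2(r^2+a^2)^2$ on $J$. Hence $J$ itself is progressive.
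\end{ex}

\begin{ex}[Real parameters]\label{ex:real}
Let $\hs=0$, let $\omega,\lambda$ be real, and let $K(r_+)\ne0$. Suppose that the first zero $r'$ of $P^{\rm rad}$ in $J$ is simple. The interval $(r_+,r')$ is vertical, and $\re\Phi_{r_+}=0$ on it. Take a straight ray from $r'$ which makes a small angle with this interval, on the side where $\re\Phi_{r_+}<0$. It spirals into $r_+$. It makes angles close to $3\pi/2$ with the real axis to the right of $r'$, so the corner can be rounded as in Lemma \ref{l:round}.

Suppose in addition that $\arg\omega=0$ and $K(r_+)>0$. If $P^{\rm rad}$ has exactly two zeros $r'<r''$ in $J$, both simple, we use a similar tilted ray from $r''$ to infinity. This gives a progressive path with
\[
\re\A=\int_{r'}^{r''}\sqrt{P^{\rm rad}}\,\frac{dr}\Delta>0 .
\]
If instead $P^{\rm rad}<0$ on $J$, then $J$ is vertical. The branch $\theta=-i\sqrt{-P^{\rm rad}}\,dr/\Delta$ equals $d\Phi_{r_+}$ and $-d\Phi_\infty$ at the two ends. A straight line crossing $J$ upwards at a small angle is then progressive, and $\re\A=0$.
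\end{ex}

\subsection{Bounds on the Wronskians}

\begin{lemma}\label{l:bound}
For bounded $\hm$ and small $h$, the functions $u_h,v_h$ are locally uniformly bounded above and are relatively compact in $L^1_{\rm loc}(\Ct\times\C)$.
\end{lemma}

\begin{proof}
\Step1 Consider a Frobenius solution $z^\beta\sum c_kz^k$ at a finite endpoint, with $c_0=1$. Here $|\beta|\le C/h$. Its coefficients satisfy
\[
k|k+2\beta||c_k|\le(k+h^{-1})^2\sum_{l<k}C^{k-l}|c_l| .
\]
The quotients $(k+h^{-1})^2/(k|k+2\beta|)$ are bounded below. By induction,
\[
|c_k|\le C^k\prod_{l=1}^k\frac{(l+h^{-1})^2}{l|l+2\beta|}.
\]
If $2\beta$ is at distance at least $1/4$ from the negative integers, then $\prod_{l\le k}|l+2\beta|\ge c^kk!$. Also $\prod_{l\le k}(l+h^{-1})\le2^{k+1+1/h}k!$. Hence $|c_k|\le C^{k+1/h}$. The solution and its derivative are thus bounded by $e^{C/h}$ at a fixed point near the endpoint.

Stirling's formula and the reflection formula give
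\[
-\log|\Gamma(1+\xi)|\le-\re\xi\,\log(1+|\xi|)+C(1+|\xi|).
\]
Therefore $|h^{-2\beta}/\Gamma(1+2\beta)|\le e^{C/h}$. This bounds $h^{-2\nu/h}\psi_+/\Gamma(1+2\nu/h)$ by $e^{C/h}$. The restriction on $2\beta$ is removed by the maximum principle in $\omega$.

\Step2 Apply the iteration in Lemma \ref{l:wkb} on the ray $\arg(\omega r)=\pi/2$, $|r|\ge r_1$, with $r_1$ large. It bounds $\psi_\infty$ and its derivative by $e^{C/h}$ at the initial point. Gronwall's inequality transports all these bounds to a fixed point of $J$. Thus $u_h,v_h\le C$ on compact sets. For $v_h$ this holds on compact subsets of $\C^2$.

\Step3 By Example \ref{ex:up} and Lemma \ref{l:wkb}, $u_h(it_0,0)$ is bounded below for a large fixed $t_0$. At $\omega=0$ the angular equation is hypergeometric. With $\ell=\max(|m|,|s|)$, its connection formula gives
\[
|G_m(0,-s^2-\tfrac14)|=2^{\ell+1}\frac{\Gamma(1+|m+s|)\Gamma(1+|m-s|)}{\Gamma(\ell+\frac12)^2}\ge\frac12 .
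\]
Now apply (F1).
\end{proof}

\subsection{Regions without quasinormal frequencies}\label{s:free}

We return briefly to the original variables. If $G_m(\omega,\lambda)=0$, integration by parts in \eqref{eq:A} gives
\begin{multline*}
(\lambda+2am\omega)\int|S|^2=\int(1-x^2)|S'|^2\\
+\int\Big(\frac{(m+sx)^2}{1-x^2}+a^2\omega^2(1-x^2)+2as\omega x\Big)|S|^2 .
\end{multline*}
Since $(m+sx)^2\ge(m^2-s^2)(1-x^2)$, we obtain
\begin{equation}\label{eq:range}
\dist\big(\lambda+2am\omega,\ [m^2,\infty)+a^2\omega^2[0,1]\big)\le s^2+2a|s\omega| .
\end{equation}

The next proposition deals with the zero energy threshold. For scalar waves on Schwarzschild, in a narrow sector, the corresponding statement is \cite[Theorem 1.2]{St26}.

\begin{prop}\label{p:low}
For every $\Theta>0$ there is $\e>0$ with the following property, stated in the original variables. Put $\varrho=(m^2+|\lambda|)^{1/2}$. Then $F_m(\omega,\lambda)\ne0$ whenever
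\[
|\arg\omega|\le\Theta,\quad\varrho\ge\e^{-1},\quad|\omega|\le\e\varrho,\quad\dist(\lambda,[m^2,\infty))\le\e\varrho^2 .
\]
\end{prop}

\begin{proof}
Suppose not, and rescale a sequence of counterexamples with $h=1/\varrho\to0$. Along a subsequence,
\[
(\omega,\lambda,\hm,\hs)\to(0,\lambda_0,m_0,0),\qquad\lambda_0\ge m_0^2,\quad\lambda_0+m_0^2=1 .
\]
Thus $P\to P_0=\lambda_0\Delta-a^2m_0^2$ on compact sets.

\Step1 For a solution of \eqref{eq:sys} put
\[
\mathcal E=|y_1|^2-|y_2|^2=\re\Big(hD\psi'\,\overline\psi\,\frac{|\sqrt P|}{\sqrt P}\Big).
\]
Along any path on which $|\kappa|\le C\re\theta$, and for small $h$,
\begin{equation}\label{eq:mono}
d\mathcal E\ge h^{-1}|y|^2\re\theta .
\end{equation}

Fix a large $r_1$. Let $\gamma_{\rm out}$ follow a logarithmic spiral from $r_1$ to $2r_1e^{i(\pi/2-\arg\omega)}$, and then the ray to infinity. On the spiral $\omega r\to0$, and on the ray $-\omega^2r^2=|\omega r|^2$. So on all of $\gamma_{\rm out}$,
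\[
P=r^2(\lambda_0+|\omega r|^2)\big(1+O(r_1^{-1})+o(1)\big),\qquad|r\p_rP|\le C|P| .
\]
Also $\re(dr/r)\ge c_\Theta|dr/r|$ on this path. If $r_1$ is large enough, \eqref{eq:mono} therefore holds on $\gamma_{\rm out}$ with the branch $\sqrt P\approx r\sqrt{\lambda_0+|\omega r|^2}$.

For $\psi_\infty$ we have $y\to0$ at infinity. Hence $\mathcal E<0$ on $\gamma_{\rm out}$, and on any backward extension of it along which \eqref{eq:mono} holds.

\Step2 Suppose that $m_0\ne0$. Then $P_0(r_+)<0$, and $P_0$ has exactly one zero in $J$, which is simple. Example \ref{ex:real} gives a path from $r_+$ to $r_1$ with the properties of a progressive path for $P_0$, and hence for $P$. Since $F_m=0$, the solution $\psi_\infty$ is a multiple of $\psi_+$. So $y\to0$ at the start of this path too. This contradicts \eqref{eq:mono}.

\Step3 Suppose that $m_0=0$. Put $r=M+\sqrt{M^2-a^2}\cosh\zeta$, so that $\theta\to d\zeta$. Let $\zeta_1>0$ correspond to $r_1$. Join $-\zeta_1$ to $\zeta_1$ by a path with increasing real part which passes just above $0$. Its image is a loop based at $r_1$ which goes once around $r_+$, and \eqref{eq:mono} holds on it. Hence $\mathcal E<0$ at both ends of the loop.

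On the other hand, $F_m=0$ means that continuation around $r_+$ multiplies $\psi_\infty$ by a constant, while $\sqrt P$ changes sign along the loop. So $\mathcal E$ has opposite signs at the two ends. This is a contradiction.
\end{proof}

By \eqref{eq:range} and Proposition \ref{p:low}, in the original variables,
\begin{equation}\label{eq:apriori}
F_m=G_m=0,\quad|\arg\omega|\le\Theta\quad\Longrightarrow\quad|m|+|\lambda|^{1/2}\le C_\Theta(1+|\omega|).
\end{equation}
In the rescaled variables, \eqref{eq:range} says that over a compact set of $\omega$ the zeros of $G_m$ lie within $O(h)$ of
\[
\N=\{(\omega,\lambda):\lambda+2a\hm\omega\in[\hm^2,\infty)+a^2\omega^2[0,1]\}.
\]

\begin{lemma}\label{l:good}
Let $\hm$ range over a bounded set. There is a disc $B_0\subset\{0<\arg\omega<\pi\}$, and for each compact $\mathcal K\subset\Ct$ a number $\Lambda$, with the following property. Near every point of $\N$ with
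\[
\omega\in\overline B_0,\qquad\text{or}\qquad\omega\in\mathcal K,\ |\lambda|\ge\Lambda,
\]
the functions $u_h$ are pluriharmonic and bounded for small $h$. This holds locally uniformly in the point and in $\hm$.
\end{lemma}

\begin{proof}
Take $B_0$ to be a small disc, in the coordinate $\log\omega$, around $it_0$ with $t_0$ large. Since $b_0>a^2$, Example \ref{ex:up} applies to the points of $\N$ over $\overline B_0$. For large $|\lambda|$ use Proposition \ref{p:low}. In both cases $F_m$ has no zeros on a fixed neighborhood of the point. Boundedness follows from Lemma \ref{l:bound} and the mean value property.
\end{proof}

\subsection{The limits of the Wronskians}\label{s:lim}

In this subsection $h=1/m$, so $\hm=1$. The polynomials $P$ are taken at $\hs=0$. Put $\Omega_\pm=a/(r_\pm^2+a^2)>0$. Let $U$ be obtained from $\Ct$ by removing, on every sheet, the half-line $\Omega_+-i[0,\infty)$ and the point $\Omega_-$. Then $U$ is open and connected. On $U$ we have $\nu\notin(-\infty,0]$ and $K(r_\pm)\ne0$.

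Let $\D$ be the algebraic curve on which $\omega K(r_+)K(r_-)=0$ or one of the two quartics has a multiple zero. Outside $\D$ each quartic defines an elliptic curve $E:y^2=P$. By a radial or angular \emph{period} we mean a function $f=\oint_c\theta$, where the cycle $c$ avoids the poles of $\theta$ and is \emph{nonzero} in $H_1(E;\Z)$. It is a multivalued holomorphic function, and
\begin{equation}\label{eq:dl}
\p_\lambda f=\pm\frac12\oint_c\frac{dz}{\sqrt P}\ne0 .
\end{equation}

The following two propositions are proved in Appendices \ref{a:geo} and \ref{a:per}.

\begin{prop}\label{p:geo}
Every point of $(U\times\C)\setminus\D$ has a neighborhood $V$, with finitely many holomorphic functions $f_i,g_j$ on $V$, such that:
\begin{enumerate}
\item each $g_j$ is an angular period, and each $f_i$ is a radial period or one of the functions $\omega-\Omega_\pm$;
\item the radial equation has a progressive path at every point of $V\setminus\bigcup_i\{\re f_i=0\}$;
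\item the angular equation has a progressive path at every point of $V\setminus\bigcup_j\{\re g_j=0\}$.
\end{enumerate}
Moreover, both functions $\re\A$ are bounded below almost everywhere on each compact subset of $U\times\C$.
\end{prop}

\begin{prop}\label{p:per}
Let $f$ be a radial period.
\begin{enumerate}
\item For every angular period $g$, we have $df\wedge dg\not\equiv0$.
\item Let $\iota(\omega,\lambda)=(-\bar\omega,\bar\lambda+4a\bar\omega)$. Near a fixed point of $\iota$, the holomorphic function $f+\overline{f\circ\iota}$ does not vanish identically.
\end{enumerate}
\end{prop}

By Proposition \ref{p:geo} and Lemma \ref{l:wkb}, $u_h$ and $v_h$ converge almost everywhere as $m\to+\infty$. By Lemma \ref{l:bound} they converge in $L^1_{\rm loc}(\Ct\times\C)$ to psh functions $u,v$. Wherever there is a progressive path,
\begin{equation}\label{eq:uv}
u=\re(\A^{\rm rad}+2\nu-2\nu\log2\nu),\qquad v=\re\A^{\rm ang}.
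\end{equation}
These functions do not depend on $s$. They are locally bounded on $U\times\C$, since a psh function is the limit of its averages over small balls.

\section{Counting the common zeros}

Put $T_h=dd^cv_h$, which is $h$ times the current of integration over the rescaled curve $\{G_m=0\}$. Put $\M_h=dd^c(u_hT_h)$. Once the two curves are known to have no common component, $\M_h$ is $h^2$ times the sum of the point masses at their intersections, counted with multiplicity. Thus
\begin{equation}\label{eq:count}
\int\chi\,d(\pr_*\M_h)=h^2\int\chi(h\omega)\,dn_m(\omega).
\end{equation}

\subsection{An upper bound}

\begin{prop}\label{p:mass}
For every $m$, the curves $\{F_m=0\}$ and $\{G_m=0\}$ have no common component. For bounded $\hm$ and small $h$, the currents $u_hT_h$ and $\M_h$ have locally uniformly bounded mass.
\end{prop}

\begin{proof}
By \eqref{eq:apriori}, a common component would project properly to $\Ct$, and hence onto it. But there are no common zeros over $\omega=it$ for large $t$. This follows from \eqref{eq:range}, \eqref{eq:apriori} and Lemma \ref{l:good}, applied with $h=t_0/t$.

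Use the coordinate $w=\log\omega$, and let $w_0$ be the center of $B_0$. Choose a smooth $q>0$ which equals $|w-w_0|^{-2}$ outside $B_0$. There $q$ is strictly subharmonic. Given a large $R_1$, take $\Lambda$ from Lemma \ref{l:good} for the set $|w-w_0|\le2R_1$. Choose $\chi\in C_c^\infty(\C;[0,1])$ equal to $1$ for $|\lambda|\le\Lambda$, and put
\[
\varphi=\chi(\lambda)\big(q(w)-R_1^{-2}+\e|\lambda|^2\big)_+^4 .
\]
For small $\e$ this function is supported in $|w-w_0|\le2R_1$. It is psh on
\[
\mathcal O=\{w\notin\overline B_0,\ |\lambda|<\Lambda\}.
\]
It is positive and strictly psh on the part of $\mathcal O$ where $|w-w_0|<R_1$.

Choose $C_0$ with $u_h\le C_0$ on $\supp\varphi$. Since $T_h$ is closed,
\[
\int\varphi\,d\M_h+\int_{\mathcal O}(C_0-u_h)T_h\wedge dd^c\varphi=-\int_{\mathcal O^c}(C_0-u_h)T_h\wedge dd^c\varphi .
\]
The right-hand side is bounded. Indeed, $T_h$ has locally bounded mass by Lemma \ref{l:bound}, and $u_h$ is bounded on $\supp T_h\cap\supp\varphi\setminus\mathcal O$ by Lemma \ref{l:good}. Both terms on the left are nonnegative, so both are bounded. Outside $\mathcal O$, Lemma \ref{l:good} gives the required bounds directly. Since $R_1$ is arbitrary, the proof is complete.
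\end{proof}

In particular, $n$ is locally finite. Taking $h=1/R$ and using \eqref{eq:apriori} and \eqref{eq:count}, we obtain the following for every compact $\mathcal K\subset\Ct$ and all large $R$:
\begin{equation}\label{eq:upper}
n_m(R\mathcal K)\le CR^2\ \text{ for all }m,\qquad n_m(R\mathcal K)=0\ \text{ for }|m|>CR .
\end{equation}

\subsection{Proof of Theorem \ref{thm:m}}\label{s:defect}

We need the following lemma.

\begin{lemma}\label{l:support}
Let $Z$ be a positive $(1,1)$-current on an open subset of $\C^2$ such that $dd^cZ$ is a signed measure. Let $f$ be holomorphic. Then the measure $Z\wedge i\,df\wedge d\bar f$ has no mass on $\{\re f=0\}$.
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(\R)$ with $\eta(t)=t^2$ near $0$, and a cutoff function $\chi$. The functions $\varphi_\e=\e^2\chi\,\eta(\re f/\e)$ tend to zero uniformly. Hence $\langle Z,dd^c\varphi_\e\rangle=\langle dd^cZ,\varphi_\e\rangle\to0$. The forms $dd^c\varphi_\e$ are uniformly bounded. They converge pointwise to a positive constant times $\chi\mathbf 1_{\{\re f=0\}}\,i\,df\wedge d\bar f$. Apply dominated convergence.
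\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:m}]
Let $h=1/m\to0$. Then $T_h\to T=dd^cv$, and $\supp T\subset\N$. By Proposition \ref{p:mass} we may pass to a subsequence along which $u_hT_h\to Q$. Then $\M_h\to\M'=dd^cQ\ge0$.

\Step1 We define the defect. Locally, let $\eta_\e$ be a radial mollifier. We have $u_h\le u_h*\eta_\e$, and the right-hand side converges uniformly to $u*\eta_\e$. Hence $Q\le(u*\eta_\e)T$. As $\e\to0$ the functions $u*\eta_\e$ decrease to $u$. So $u$ is locally integrable with respect to $T$, the positive measure $\M=dd^c(uT)$ is well defined, and
\[
Z=uT-Q\ge0,\qquad dd^cZ=\M-\M' .
\]

The current $Z$ vanishes on any open set where $T_h=0$ for small $h$. It also vanishes where the $u_h$ are pluriharmonic, since there they converge locally uniformly. The same is true of $\M$ and $\M'$. By Lemma \ref{l:good}, $\pr$ is proper on the supports of $Z$, $\M$ and $\M'$, and $Z=0$ over $B_0$.

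\Step2 We show that $\supp Z\cap(U\times\C)$ is contained in a countable union of complex curves. Let $V,f_i,g_j$ be as in Proposition \ref{p:geo}. By Lemma \ref{l:wkb} and Step 1,
\[
\supp Z\cap V\subset\bigcup_{i,j}\{\re f_i=\re g_j=0\}.
\]
Where $df_i\wedge dg_j\ne0$, the form $i\,df_i\wedge d\bar f_i+i\,dg_j\wedge d\bar g_j$ is strictly positive. By Lemma \ref{l:support}, $Z$ has no mass on that part of $\{\re f_i=\re g_j=0\}$. Since there are only finitely many pairs,
\[
\supp Z\cap V\subset\bigcup_{i,j}\{df_i\wedge dg_j=0\}.
\]
Each set on the right is a proper analytic subset of $V$. This follows from Proposition \ref{p:per}(1), or from \eqref{eq:dl} if $f_i=\omega-\Omega_\pm$. Countably many sets $V$ cover $(U\times\C)\setminus\D$, which proves the claim.

\Step3 On $U\times\C$ the functions $u,v$ are locally bounded. By (F2) and Step 2, $\M$ has no mass on $\supp Z$ there. Since $dd^cZ$ is supported in $\supp Z$,
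\[
dd^cZ=-\mathbf 1_{\supp Z}\,\M'\le0\qquad\text{on }U\times\C .
\]
Therefore $\pr_*Z$ is a nonnegative superharmonic function on $U$. It vanishes on $B_0\subset U$, and $U$ is connected. By the minimum principle, $\pr_*Z=0$ on $U$.

\Step4 The complement of $U$ lies in the lines $\re\omega=\Omega_\pm$. By Lemma \ref{l:support} with $f=\omega-\Omega_\pm$, the measure $Z\wedge i\,d\omega\wedge d\bar\omega$ has no mass over these lines. So $\pr_*Z=0$ on all of $\Ct$. Applying $dd^c$ gives $\pr_*\M'=\pr_*\M=\rho$.

This limit does not depend on the subsequence. By \eqref{eq:apriori}, the supports of the $\M_h$ are uniformly bounded in $\lambda$ over compact sets of $\omega$. Hence $\pr_*\M_h\to\rho$, and \eqref{eq:count} gives the theorem.
\end{proof}

\subsection{Two properties of the limit}\label{s:rho}

\begin{prop}\label{p:cut}
The measure $\rho$ has no mass on $\{\re\omega=0\}$.
\end{prop}

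\begin{proof}
This set is contained in $U$. When $\re\omega=0$, the number $\omega^2$ is real. So the part of $\N$ over this set lies in the totally real plane
\[
\mathcal T=\{\re\omega=0,\ \im(\lambda+2a\omega)=0\}.
\]
This plane is the fixed set of $\iota$. By (F2) we may ignore $\D$ and work in a set $V$ from Proposition \ref{p:geo}. There $\supp\M\subset\N\cap\bigcup_i\{\re f_i=0\}$.

The walls $\re\omega=\Omega_\pm$ do not meet $\mathcal T$. If $f_i$ is a radial period, then
\[
\mathcal T\cap\{\re f_i=0\}\subset\{f_i+\overline{f_i\circ\iota}=0\}.
\]
By Proposition \ref{p:per}(2) the set on the right is a proper analytic subset. It has no mass by (F2).
\end{proof}

\begin{prop}\label{p:pos}
The support of $\rho$ meets the ray $\arg\omega=0$.
\end{prop}

\begin{proof}
\Step1 We compute $T$ near the real region
\[
\mathcal R=\{\arg\omega=0,\ \lambda>(a\omega-1)^2\}.
\]
On $\mathcal R$ the polynomial $P^{\rm ang}$ is quadratic in $x^2$, negative at $0$ and positive at $\pm1$. So it has exactly two zeros $\pm x_0$ in $(-1,1)$, both simple. Put
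\[
I(\omega,\lambda)=\int_{-x_0}^{x_0}\frac{\sqrt{-P^{\rm ang}}}{1-x^2}\,dx,\qquad\p_\lambda I>0 .
\]
The interval $(-1,1)$ consists of two horizontal rays and a vertical segment, which meet at angles $3\pi/2$. For nearby complex parameters we keep the rays horizontal and join the two zeros by a straight segment. This segment is nonvertical when $\im I\ne0$. By Lemma \ref{l:round},
\[
v=\re\big(\Phi_{-1}(-x_0)+\Phi_1(x_0)\big)+|\im I|
\]
near $\mathcal R$. The first term is pluriharmonic. Hence, near $\mathcal R$,
\begin{equation}\label{eq:lam}
T=\frac1\pi\int_\R[I=\tau]\,d\tau,\qquad\M=\frac1\pi\int_\R dd^c\big(u\,[I=\tau]\big)\,d\tau .
\end{equation}

\Step2 We show that $u$ is not harmonic on the curves $I=\tau$ for large $\tau$. Choose $\omega_1$ so large that the following hold for $\omega\ge\omega_1$: $K(r_+)>0$, the parabola $\lambda=b_0\omega^2$ lies in $\mathcal R$, and $P^{\rm rad}<0$ on $J$ along this parabola. This is possible by \eqref{eq:b0} and $b_0>a^2$.

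Along the parabola $-P^{\rm ang}\ge c\omega^2$ for small $|x|$, so $I\to\infty$ as $\omega\to\infty$. Also $I\to\infty$ as $\lambda\to\infty$ with $\omega$ fixed. Thus for large $\tau$ the real level set $I=\tau$ contains an arc in $\mathcal R$ which starts at $\omega=\omega_1$, with $\lambda$ large, and ends on the parabola.

At the start of the arc, $P^{\rm rad}$ has one zero near each of $r_\pm$ and $\pm\sqrt\lambda/\omega_1$. Exactly two of them lie in $J$. By Example \ref{ex:real}, the function
\[
u-\re(2\nu-2\nu\log2\nu)
\]
is positive at the start of the arc and vanishes on a subarc at its end. So it is not real analytic along the arc. The subtracted term is pluriharmonic near the arc. Hence $u$ is not harmonic on any neighborhood of the arc in the complex curve $I=\tau$.

Let $\tau$ vary in a compact interval. By \eqref{eq:lam}, $\M$ has positive mass in every neighborhood of the union of the corresponding arcs. This union is a bounded subset of $\mathcal R$ on which $\omega\ge\omega_1$, and the proposition follows.
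\end{proof}

\subsection{Summing over the azimuthal number}

\begin{proof}[Proof of Theorem \ref{thm:equi} and the main result]
Conjugate \eqref{eq:R} and \eqref{eq:A}, and replace $x$ by $-x$. This shows that $n_{-m}$ is the image of $n_m$ under the reflection $\arg\omega\mapsto\pi-\arg\omega$. Let $\check\rho$ be the image of $\rho$ under the same reflection.

Fix $\chi\in C_c(\Ct)$. For $t>0$ let $m(t,R)$ be the least element of $s+\Z$ which is at least $tR$. By Theorem \ref{thm:m},
\[
R^{-2}\int\chi(\omega/R)\,dn_{m(t,R)}(\omega)\longrightarrow t^2\int\chi(t\omega)\,d\rho(\omega).
\]
By \eqref{eq:upper}, the left-hand side is uniformly bounded and vanishes for large $t$. Its integral over $t>0$ equals $R^{-3}\sum_{m>0}\int\chi(\omega/R)\,dn_m$, up to $O(R^{-1})$. The term $m=0$ is also $O(R^{-1})$. Dominated convergence gives the limit in Theorem \ref{thm:equi}, with
\[
\int\chi\,d\mu=\int_0^\infty t^2\int\chi(t\omega)\,d(\rho+\check\rho)(\omega)\,dt .
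\]
This measure is homogeneous of degree $3$ and independent of $s$. Its remaining properties follow from Propositions \ref{p:cut} and \ref{p:pos}.

By homogeneity, $\mu$ has no mass on circles. It also has none on $\p\Sigma$. So for every $\delta>0$,
\[
R^{-3}n(\Sigma\cap\{\delta R<|\omega|\le R\})\longrightarrow\mu(\Sigma\cap\{\delta<|\omega|\le1\}).
\]
Summing \eqref{eq:upper} over $m$ and over dyadic annuli gives
\[
n(\Sigma\cap\{1\le|\omega|\le\delta R\})\le C(1+\delta^3R^3).
\]
Letting $\delta\to0$, we conclude that $N(R)/R^3$ converges to
\[
\mu(\Sigma\cap\{|\omega|\le1\})=2\int_0^\infty t^2\rho(\Sigma\cap\{|\omega|\le1/t\})\,dt=\frac23\int_\Sigma|\omega|^{-3}d\rho .
\]
This number is finite by homogeneity, and positive by Proposition \ref{p:pos}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{p:geo}}\label{a:geo}

Fix $p_0\in U\times\C$, possibly on $\D$. All constants below are uniform for $p=(\omega,\lambda)$ near $p_0$.

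The metric $|\theta|$ on $X$ is complete. It has half-infinite cylinders at the two zeros of $D$ and a planar end at infinity. It is flat except at the zeros of $P$, where the cone angle is at least $3\pi$. So the universal cover $\widetilde X$ is a CAT(0) space \cite[Chapter II.4]{BH}. In particular, two points are joined by a unique geodesic, and local geodesics are geodesics. A geodesic is straight except at zeros of $P$, where it makes angles at least $\pi$ on both sides. A straight segment between two zeros, with none in its interior, is called a \emph{saddle connection}.

\Step1 \emph{The radial geodesic.} For large $C_1$, consider the lifts determined by $J$ of
\[
H_1=\{\re(\Phi_{r_+}/\nu)\le-C_1\},\qquad H_2=\{\re\Phi_\infty\le-C_1\}.
\]
The second is taken in the sector around $\arg(\omega r)=\pi/2$. Both are flat half-planes. Parametrize their boundary lines $\beta_1,\beta_2$ by arclength, starting from base points in a fixed compact set. We claim that
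\begin{equation}\label{eq:dist}
d(\beta_1(\tau_1),\beta_2(\tau_2))\ge|\tau_1|+|\tau_2|-C .
\end{equation}

Choose $r_1$ so large that $\theta=\pm i\omega(1+O(r_1^{-1}))dr$ for $|r|\ge r_1$, with a small error. Choose $C_1$ so that $H_2$ lies over this region. After its last crossing of $|r|=r_1$, the geodesic from $\beta_1(\tau_1)$ to $\beta_2(\tau_2)$ is straight. Its Euclidean direction is then almost constant, so $\arg r$ varies by less than $2\pi$ along it. Since $\arg r$ is bounded on $H_2$, the last crossing lies in a fixed compact subset of $\widetilde X$. The triangle inequality gives \eqref{eq:dist}, because $\beta_1$ and $\beta_2$ are geodesics.

Since $\nu\notin(-\infty,0]$, the direction $\xi=e^{i\arg\nu/2}$ in the coordinate $\Phi_{r_+}$ satisfies
\[
\re\xi>0,\qquad\re(\xi/\nu)>0 .
\]
So it points out of $H_1$, and $\re\Phi_{r_+}$ increases along it. Let $c_1\in(-1,1)$ be the cosine of its angle with $\dot\beta_1$. By \eqref{eq:dist}, the function
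\[
d(\beta_1(\tau_1),\beta_2(\tau_2))+c_1\tau_1
\]
attains its minimum, at a point with $|\tau_1|+|\tau_2|\le C$. By the first variation formula, the minimizing geodesic leaves $H_1$ in the direction $\xi$ and enters $H_2$ orthogonally. Extend it by straight rays in $H_1$ and $H_2$.

The resulting geodesic $\gamma$ satisfies the conditions at the ends in Lemma \ref{l:round}. Its middle part has bounded length and lies in a fixed compact set. The right-hand side of \eqref{eq:var} is bounded below.

\Step2 \emph{The angular geodesic.} At $x=\pm1$ the exponent is $\frac12$, so the closed geodesics of the two cylinders are vertical. Fix one in each cylinder. By Arzel\`a--Ascoli there is a shortest path between them in the homotopy class of $J$, with sliding endpoints. It meets them orthogonally. Extending it by horizontal rays gives a geodesic $\gamma$ with the same properties as in Step 1.

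\Step3 \emph{Vertical saddle connections.} Let $p\notin\D$, and let $\sigma$ be a vertical saddle connection. It is a simple arc or a simple loop. Its preimage in $E$ is a cycle $\hat\sigma$ with $\oint_{\hat\sigma}\theta=\pm2\int_\sigma\theta$, and this number is purely imaginary. If $\sigma$ joins distinct zeros, then $\hat\sigma$ is nonzero in $H_1(E;\Z)$.

If $\sigma$ is a loop, it has angle $\pi$ on one side and $2\pi$ on the other. By the argument principle, in the form of Teichm\"uller's lemma \cite[\S14]{Str}, the orders of the zeros and poles of $\theta^2$ on the first side add up to $-2$. The poles have orders $-2,-2,-4$, and there are three other zeros. So there are two possibilities.
\begin{itemize}
\item This side contains exactly two zeros. Then $\hat\sigma$ is again nonzero in $H_1(E;\Z)$.
\item It contains one double pole and nothing else. Then it is a half-infinite cylinder, and $\int_\sigma\theta$ is $\pm2\pi i$ times the residue. We call $\sigma$ a \emph{pole loop}.
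\end{itemize}
In the radial case, a vertical pole loop requires $\re\omega=\Omega_+$ or $\re\omega=\Omega_-$. In the angular case pole loops are always vertical, and we must exclude them from $\gamma$.

\Step4 \emph{The angular geodesic avoids pole loops.} Assume that $\gamma$ contains a pole loop and no vertical saddle connection of another kind. Lift $\gamma$ to $\widetilde X$ and take a maximal run of consecutive traversals of this loop. The run lies on the boundary of a flat half-plane $H$. It goes from a zero $z$ to $\mathsf gz$, where $\mathsf g\ne1$ is a deck transformation preserving $H$.

The pieces before and after the run are nonvertical, since two different pole loops cannot share a simple zero. Neither end of $\gamma$ lies in $H$. Otherwise, by convexity, $\gamma$ would be straight from the run to that end, whereas the run is vertical and the end is horizontal.

At $\mathsf gz$, measure angles outside $H$, from $0$ for the forward direction of $\p H$ to $2\pi$ for the backward direction. The geodesic $\gamma$ uses the direction $2\pi$ and a direction in $(0,\pi)$. Its translate $\mathsf g\gamma$ uses the direction $0$ and a direction in $(\pi,2\pi)$. So they cross at $\mathsf gz$. By uniqueness of geodesics they meet nowhere else.

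Their four ends lie in four different lifts of the cylinders. Indeed, $\mathsf g$ preserves only the lift contained in $H$, and the two ends of $\gamma$ lie over different poles. Their intersection number modulo $2$ is therefore unchanged by homotopies that keep the ends in these lifts. It equals $1$. But the corresponding two lifts of $J$ are disjoint, which is a contradiction.

\Step5 \emph{Conclusion.} By Steps 3 and 4, $\gamma$ has no vertical piece unless one of its saddle connections gives a period with zero real part, or, in the radial case, $\re\omega=\Omega_\pm$. By \eqref{eq:dl} this excludes a set of measure zero. Elsewhere Lemma \ref{l:round} gives a progressive path with $\re\A\ge-C$. This proves the last statement of the proposition.

It remains to show that only finitely many periods occur near a point $p_0\notin\D$. Let $E^\circ$ be $E$ with the poles of $\theta$ removed. These surfaces form a smoothly trivial family near $p_0$. Choose closed one-forms representing a basis of $H^1(E^\circ;\R)$ which vanish near the four ramification points. Over a compact subset of $X$ they are bounded by $C|\theta|$.

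The saddle connections $\sigma$ of $\gamma$ have bounded length and lie in a fixed compact set. So the integrals of these forms over $\hat\sigma$ are bounded. The classes of the cycles $\hat\sigma$ therefore lie in a finite subset of the lattice $H_1(E^\circ;\Z)$. We take for $f_i$ and $g_j$ the periods of those classes in this subset which are nonzero in $H_1(E;\Z)$, and add $\omega-\Omega_\pm$ to the radial list. \qed

\section{Proof of Proposition \ref{p:per}}\label{a:per}

Periods continue analytically along paths avoiding $\D$, and holomorphic identities between them persist. We use the following observation.

\begin{lemma}\label{l:mon}
Fix $\omega$, and suppose that the curves $E$ are smooth for all but finitely many $\lambda$. Suppose that they have a nodal degeneration at $\lambda_0$, with vanishing cycle $\delta\ne0$ in $H_1(E;\Z)$. Then any nonzero class $c$ can be transported, along a path in the $\lambda$-plane avoiding any given finite set, to a class near $\lambda_0$ with $c\cdot\delta\ne0$.
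\end{lemma}

\begin{proof}
Otherwise every transport of $c$ is a multiple of $\delta$, so the monodromy preserves $\delta$ up to sign. Complete $\delta$ to an oriented basis $(\delta,\delta')$, and put
\[
\tau=\oint_{\delta'}\frac{dz}{\sqrt P}\Big/\oint_\delta\frac{dz}{\sqrt P}.
\]
Then $\im\tau>0$, and monodromy changes $\tau$ by integers. So $e^{2\pi i\tau}$ is a bounded holomorphic function on the complement of a finite set, and is constant. But it is nonzero and tends to zero at $\lambda_0$.
\end{proof}

\begin{proof}[Proof of (1)]
Suppose that $df\wedge dg\equiv0$. Put $b=a\omega$ and consider the parabola $\Pi=\{\lambda=(b-1)^2\}$. On $\Pi$,
\[
P^{\rm ang}=x^2(1-b^2+b^2x^2),
\]
so the angular curve generically has one node. The radial curve is smooth at a generic point of $\Pi$. Indeed, as $\omega\to\infty$ along $\Pi$,
\[
\omega^{-2}P^{\rm rad}\to a^2\Delta-(r^2+a^2)^2=-r(r^3+a^2r+2Ma^2),
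\]
and this polynomial has four distinct zeros.

By Lemma \ref{l:mon} we may continue $f$ and $g$ to a neighborhood of a generic point of $\Pi$ in such a way that the cycle $c$ of $g$ has $k=c\cdot\delta\ne0$. There $f$ is holomorphic and $df\ne0$. The vanishing period $g_\delta$ is holomorphic and vanishes to first order on $\Pi$. By the Picard--Lefschetz formula,
\[
g=\pm\frac k{2\pi i}\,g_\delta\log g_\delta+\tilde g,\qquad\tilde g\text{ holomorphic}.
\]
Continuing $df\wedge dg=0$ around $\Pi$ gives $df\wedge dg_\delta=0$. Hence $dg\wedge dg_\delta=0$, and then $d\tilde g\wedge dg_\delta=0$. So $\tilde g$ is locally constant on $\Pi$.

On the other hand, $\tilde g|_\Pi$ is the integral of $\theta$ over the limit of $c$ on the nodal curve. On its normalization $y^2=1-b^2+b^2x^2$ we have
\[
\theta=\frac{y^2\,dy}{1-y^2}.
\]
The two preimages of the node are at $y=\pm y_0$, where $y_0=\sqrt{1-b^2}$. The limit of $c$ lifts to $\pm k$ times a path between them, plus closed cycles. Closed cycles contribute constants. Therefore
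\[
\tilde g|_\Pi=\pm k\Big(\log\frac{1+y_0}{1-y_0}-2y_0\Big)+\text{const}.
\]
This is not constant in $b$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of (2)]
On the line $\lambda=0$ we have $P^{\rm rad}=-K^2$. For generic $\omega$ the radial curve has two nodes there. Their vanishing cycles agree up to sign in $H_1(E;\Z)$, and the local monodromy is $c\mapsto c\pm2(c\cdot\delta)\delta$. By Lemma \ref{l:mon} and \eqref{eq:dl}, some continuation of $\p_\lambda f$ is not single valued around this line.

The map $\iota$ sends this line to the line $\lambda=-4a\omega$, where $P^{\rm rad}=-4a\omega\Delta-K^2$. For large $\omega$ the four zeros of this polynomial are close to $\pm ia$ and satisfy
\[
r^2+a^2=\pm\big(-4a\Delta(r)/\omega\big)^{1/2}+a/\omega .
\]
Since $\Delta(\pm ia)=\mp2iMa\ne0$, they are distinct. So every branch of $f$ is holomorphic near a generic point of the line $\lambda=-4a\omega$. Equivalently, every branch of $\overline{f\circ\iota}$ is holomorphic near a generic point of the line $\lambda=0$.

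If $f=-\overline{f\circ\iota}$ held on an open set, it would persist along all paths avoiding $\D\cup\iota(\D)$. Every branch of $f$ would then be single valued around $\lambda=0$, which we have seen is false.
\end{proof}

\end{document}
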